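# CONVEX COMBINATIONS OF CONSTRAINTS AND BOUNDING THE DISCREPANCY OF NONADDITIVE FUNCTIONS

Claude

*Autonomous unpublished manuscript*

We prove that any $n$ odd functions on a discrete cube, each with Lipschitz constant 1, are simultaneously at most $80\sqrt n$ in absolute value at some vertex. This extends Spencer's theorem to nonadditive functions, removes the factor $\sqrt{\log n}$ from the known bound, and is optimal up to the constant. As consequences, we determine the order of the Lipschitz constant that guarantees a pure approximate equilibrium in games with a fixed number of actions, and the order of the chromatic number of a family of generalized Kneser graphs. The proof attaches to every point its own convex combination of the constraints and randomizes it with anticommuting signs.

**1. Introduction.** By a theorem of Spencer [17], given $n$ subsets of a finite set, one can color the points with two colors so that the imbalance of every subset is $O(\sqrt n)$. Reducing to $n$ points and then coloring at random gives the same bound with an extra factor $\sqrt{\log n}$. All the proofs known to us that remove this factor use the linearity of the imbalance as a function of the coloring. In a number of problems, however, the quantities to be balanced are not linear, and one knows only that they change little when a single point is recolored. For such problems the logarithm has remained. The purpose of this paper is to remove it.

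We use the following notation. Let $Q_N=\{-1,1\}^N$ and let $d$ be the Hamming distance on $Q_N$. Two points of $Q_N$ are *neighbors* if they differ in one coordinate, and two points of $\mathbb Z^n$ are neighbors if their $\ell_1$-distance is 1. A real function on either set is *$L$-Lipschitz* if its values at neighbors differ by at most $L$. It is *odd* if $f(-x)=-f(x)$. Three examples show where such functions arise.

*Dividing items.* Each of $n$ agents assigns a value $V_j(S)$ to every set $S$ of items, and the items are to be split into two parts that all agents find nearly equal. The difference $V_j(S)-V_j(S^c)$ is an odd function on the cube. It is Lipschitz if marginal values are bounded, but it is linear only for special valuations, such as additive ones. The additive case is treated in [14] and the general case in [9].

*Lipschitz games* [5]. There are $n$ players with $m$ actions each. A game is *$\lambda$-Lipschitz* if the payoff of a player changes by at most $\lambda$ when one opponent changes action. A profile of pure actions is a *pure $\varepsilon$-equilibrium* if no player gains more than $\varepsilon$ by deviating. One asks how small $\lambda$ has to be for such a profile to exist.

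*Kneser-type graphs.* For integers $1\le s<N$, let $G(N,s)$ be the graph on $Q_N$ in which $x$ and $x'$ are adjacent when $d(x,-x')\le s$. Let $K(2N,N,s)$ be the graph on the $N$-element subsets of a $2N$-element set in which two subsets are adjacent when they share at most $s$ elements. Each color class of a proper coloring of $G(N,s)$ is far from its reflection, and so defines an odd Lipschitz function that is large on this class.

Our argument bears some resemblance to the analysis of voting classifiers by Koltchinskii and Panchenko [12]. Building on an argument of Maurey, they replace a convex combination by a random sum and let a margin absorb the error. Their main point is that the cost can be charged to the individual combination, through the decay of its weights or the variance of the random sum, and need not be charged to the whole class.

We work with convex combinations of constraints. Informally, the argument runs as follows. Suppose that every point violates one of the $2n$ constraints $\pm f_j\le r$. We give each point its own convex combination $(w_\alpha)$ of the constraints, favoring those that are most violated there. The violation acts as a margin: it prevents two opposite constraints from both receiving much weight.

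With independent random signs, the sum $\sum_\alpha\sqrt{w_\alpha}\,\varepsilon_\alpha$ has variance 1. With anticommuting signs, its square equals this variance identically, so no union bound is needed. We realize such signs as shifts of a lattice. The weights do not commute with the shifts, but they can be chosen so that large weights vary quickly and small ones slowly. The total error is then a convex combination of errors of constant size, and the sum is an invertible operator. Finally, a parity argument shows that oddness is incompatible with invertibility.

The operator part of the proof has no counterpart in [12], and it draws on several other sources.

- The weights are the barrier weights of Batson, Spielman and Srivastava [8], in the form given in [1]. Pesenti and Vladu [16] used them to reprove Spencer's theorem.
- The signed shifts are the staggered fermions of [19]. The same signs appear in Huang's work on the cube [10], and in dimension one our operator is the chain of [18].
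- Locating the zeros of a map by perturbing a Dirac-type operator goes back to Witten [21]. See [13] for a lattice method of this kind and [20] for an application to several Lipschitz functions on a manifold.
- The parity argument is a discrete version of the trace computations in [4, 15].

**2. Main results.** Let $f_1,\dots,f_n$ be odd 1-Lipschitz functions on $Q_N$. The best bound that we know of in this generality is

$$
\min_{x\in Q_N}\ \max_{j\le n}|f_j(x)|\le K\sqrt{n\log(2n)},\tag{2.1}
$$

where $K$ is an absolute constant. It is the two-color case of a theorem of Dupré la Tour and Fujii [9]. To see where the logarithm comes from, extend the functions multilinearly to $[-1,1]^N$. The Borsuk–Ulam theorem provides a common zero with at most $n$ coordinates different from $\pm1$. This zero is a convex combination of vertices. A random vertex drawn from it satisfies (2.1), by the bounded differences inequality and a union bound over $j$.

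The same randomization underlies the result of Azrieli and Shmaya [5] that a $\lambda$-Lipschitz game has a pure $\varepsilon$-equilibrium whenever

$$
\lambda\le\frac{\varepsilon}{\sqrt{8n\log(2mn)}}.\tag{2.2}
$$

They also construct two-action games with $\lambda$ of order $n^{-1/2}$ and no pure $1/3$-equilibrium. The gap between these results is recalled in [6], and a connection between approximate equilibria and linear discrepancy is developed in [3].

It is natural to try to improve (2.1) by fixing the coordinates in stages, as in the linear case. The difficulty is that the functions stop being odd once some coordinates are fixed, and oddness cannot be weakened to having mean zero. For instance, let $S=\sum_k x_k$. The functions $S/2$ and $(|S|-\mathbb E|S|)/2$ are 1-Lipschitz and have mean zero under the uniform distribution, yet at every vertex one of them is of order at least $\sqrt N$ in absolute value.

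Our main result removes the logarithm and allows each function its own tolerance.

THEOREM 1. *Let $f_1,\dots,f_n$ be odd functions on $Q_N$, where $f_j$ is $L_j$-Lipschitz, $L_j>0$. If $r_1,\dots,r_n>0$ satisfy*

$$
\sum_{j=1}^n\frac{L_j^2}{r_j^2}\le\frac1{80^2},\tag{2.3}
$$

*then there exists $x\in Q_N$ such that $|f_j(x)|\le r_j$ for all $j$. In particular, if all the functions are 1-Lipschitz, then for every $N$*

$$
\min_{x\in Q_N}\ \max_{j\le n}|f_j(x)|\le80\sqrt n.\tag{2.4}
$$

The order of (2.4) cannot be improved even for linear functions. If $N=n$ is a power of 2 and $b_1,\dots,b_n$ are the rows of a Hadamard matrix, then $f_j(x)=\langle b_j,x\rangle/2$ satisfy $\sum_jf_j(x)^2=n^2/4$ at every vertex. Spencer's theorem, with a larger constant, is a special case of (2.4) and is not used in the proof.

EXAMPLE. (a) One can take $r_j=80(\sum_iL_i^2)^{1/2}$ for all $j$. If $L_j=j^{-\beta}$ with $\beta>1/2$, this bound depends on neither $n$ nor $N$.

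(b) If $L_j=1$, one can take $r_j=K\sqrt j\,\log(j+1)$ with an absolute constant $K$. The $j$th function is then balanced nearly as well as if there were only $j$ functions.

Theorem 1 will be derived from the following statement, which can be viewed as a quantitative form of Tucker's lemma.

THEOREM 2. *Let $H_1,\dots,H_n$ be functions on $\mathbb Z^n$, where $H_j$ is $L_j$-Lipschitz, $L_j>0$. Suppose that $H_j(-y)=-H_j(y)$ for all $j$ and all but finitely many $y$. If* (2.3) *holds, then there exists $y\in\mathbb Z^n$ such that $|H_j(y)|\le r_j$ for all $j$.*

We now return to the three examples. The first corollary replaces $\sqrt{n\log n}$ by $\sqrt n$ in the results of [9] on division into two parts.

COROLLARY 1. *Let $V_1,\dots,V_n$ be real functions on the subsets of a finite set of items.*

(a) *If adding one item to a set changes each $V_j$ by at most 1, then there is a set $S$ with $|V_j(S)-V_j(S^c)|\le160\sqrt n$ for all $j$.*

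(b) *Without any assumption on the $V_j$, there is a partition into two parts with the following property. For each agent and each part, moving at most $160\sqrt n$ items between the parts makes that part at least as valuable to the agent as the other one.*

COROLLARY 2. *Every $\lambda$-Lipschitz game with $n$ players and $m$ actions per player has a pure $\varepsilon$-equilibrium, provided that*

$$
\lambda\le\frac{\varepsilon}{320\sqrt{mn}}.
$$

Together with the example of [5], this shows that for every fixed $m\ge2$ the critical Lipschitz constant for pure $1/3$-equilibria has order exactly $n^{-1/2}$. When $m$ is large compared with $\log n$, the condition (2.2) remains the better one.

The graphs $G(N,s)$ with $s$ of order $\sqrt N$ appear in the work of Alon, Hassidim, Lubetzky, Stav and Weinstein [2] on index coding, where the Lovász–Kneser theorem gives a lower bound of order $s$ on the chromatic number $\chi$. Balogh, Cherkashin and Kiselev [7] used Hadamard matrices to color generalized Kneser graphs with $O(s^2)$ colors. The argument behind (2.1) gives a lower bound of order $s^2/\log s$. We recall this bound being attributed to Kiselev and Kupavskii, and we know of no better one.

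COROLLARY 3. *For all $1\le s<N$,*

$$
\chi(K(2N,N,s))\ge\chi(G(N,s))>\frac{s^2}{160^2}.
$$

*If $N\ge4s^2$, then both chromatic numbers are at most $16s^2$.*

In particular, for each fixed $0<c\le1/2$, the chromatic number of $G(N,\lfloor c\sqrt N\rfloor)$ is of order $N$.

**3. Proofs.** Theorem 2 will follow from two statements about operators on $\ell_2(\mathbb Z^n)$. Theorem 3 gives a sufficient condition for invertibility, and Theorem 4 gives an obstruction to it.

We write $B(y,z)$ for the matrix entries of an operator $B$, and $[B,C]=BC-CB$. A function is identified with the operator of multiplication by it. A bounded operator is called *local* if $B(y,z)=0$ unless $y$ and $z$ are neighbors. In particular, its diagonal is zero.

Let $\Lambda=\{1,\dots,n\}\times\{+1,-1\}$, and let $e_1,\dots,e_n$ be the standard basis of $\mathbb Z^n$. For $\alpha=(j,\sigma)\in\Lambda$ define

$$
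(X_\alpha\psi)(y)=(-1)^{y_1+\dots+y_{j-1}}\,\psi\big(y+\sigma(-1)^{y_j}e_j\big).
$$

The map $y\mapsto y+\sigma(-1)^{y_j}e_j$ is an involution that changes only the $j$th coordinate. Hence $X_\alpha$ is local and self-adjoint, and $X_\alpha^2=I$.

If $i<j$, the involutions underlying $X_{i,\sigma}$ and $X_{j,\tau}$ commute. The first of them reverses the sign factor of $X_{j,\tau}$, while the second preserves the sign factor of $X_{i,\sigma}$. Therefore

$$
X_{i,\sigma}X_{j,\tau}=-X_{j,\tau}X_{i,\sigma}\qquad(i\ne j).\tag{3.1}
$$

The reflection $(R\psi)(y)=\psi(-y)$ satisfies

$$
RX_{j,\sigma}R=X_{j,-\sigma}.\tag{3.2}
$$

THEOREM 3. *Let $u_\alpha$, $\alpha\in\Lambda$, be positive functions on $\mathbb Z^n$ such that each $1/u_\alpha$ is $\frac15$-Lipschitz and, at every point,*

$$
\sum_{\alpha\in\Lambda}u_\alpha^2=1,\qquad\sum_{j=1}^nu_{j,+}u_{j,-}\le\frac18.\tag{3.3}
$$

*Let $A=\sum_\alpha X_\alpha u_\alpha$. Then $A+A^*$ is invertible.*

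THEOREM 4. *If $D$ is a self-adjoint local operator and $RDR-D$ has finite rank, then $D$ is not invertible.*

For the proof of Theorem 3 we need an operator form of Bernstein's inequality for exponential sums. It is classical, and we include the short argument.

LEMMA 1. *Let $B$ be local and let $v$ be $\delta$-Lipschitz. Then the matrix $(v(y)-v(z))B(y,z)$ defines an operator $[v,B]$ of norm at most $\delta\|B\|$.*

PROOF. For $k\ge0$ put $t_k=(2k+1)\pi/(2\delta)$ and $p_k=8/(\pi^2(2k+1)^2)$, so that $\sum_kp_k=1$. The Fourier series of the triangular wave gives

$$
s=\delta\sum_{k\ge0}p_k(-1)^k\sin(t_ks),\qquad|s|\le\delta.
$$

We apply this with $s=v(y)-v(z)$ for neighbors $y,z$. The matrix $\sin(t(v(y)-v(z)))B(y,z)$ is that of

$$
\frac1{2i}\big(e^{itv}Be^{-itv}-e^{-itv}Be^{itv}\big),
$$

which has norm at most $\|B\|$. Thus $[v,B]/\delta$ is a convex combination of operators of norm at most $\|B\|$. □

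PROOF OF THEOREM 3. Put $\delta=1/5$, $v_\alpha=1/u_\alpha$ and $a=\|A\|$. The number $a$ is finite, since $u_\alpha\le1$.

*Step* 1 (Properties of the weights). For neighbors $y,z$ we have

$$
|u_\alpha(y)-u_\alpha(z)|\le\delta u_\alpha(y)u_\alpha(z),\qquad u_\alpha(z)\le(1+\delta)u_\alpha(y).\tag{3.4}
$$

The first inequality restates the Lipschitz condition on $v_\alpha$, and the second follows from it because $u_\alpha\le1$. Comparing matrix entries shows that, for every local $B$,

$$
[B,u_\alpha]=u_\alpha[v_\alpha,B]u_\alpha.\tag{3.5}
$$

Since the $u_\alpha^2$ are the weights of a convex combination at every point, any bounded operators $B_\alpha$ satisfy

$$
\Big\|\sum_\alpha u_\alpha B_\alpha u_\alpha\Big\|\le\max_\alpha\|B_\alpha\|.\tag{3.6}
$$

Indeed, $\sum_\alpha\|u_\alpha\varphi\|\,\|u_\alpha\psi\|\le\|\varphi\|\,\|\psi\|$ by the Cauchy–Schwarz inequality. It is (3.6) that keeps $n$ out of all the estimates below. As a first application, (3.5), (3.6) and Lemma 1 give

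$$
\|A-A^*\|=\Big\|\sum_\alpha[X_\alpha,u_\alpha]\Big\|\le\delta.\tag{3.7}
$$

*Step* 2 (The variance identity). We have $A^*A=\sum_{\alpha,\beta}u_\alpha X_\alpha X_\beta u_\beta$. Let

$$
S=\sum_{\alpha,\beta}u_\alpha X_\beta X_\alpha u_\beta.
$$

By (3.1), the terms of $A^*A+S$ in which $\alpha$ and $\beta$ have different first indices cancel. The terms with $\alpha=\beta$ add up to $2I$. Hence

$$
A^*A+S=2I+W,\tag{3.8}
$$

where

$$
W=\sum_{j=1}^n\big(u_{j,+}Z_ju_{j,-}+u_{j,-}Z_ju_{j,+}\big),\qquad Z_j=X_{j,+}X_{j,-}+X_{j,-}X_{j,+}.
$$

The operator $W$ is self-adjoint, so its norm is at most the supremum of its absolute row sums. Each of the two products in $Z_j$ has one nonzero entry in row $y$. This entry has absolute value 1 and lies two steps away from $y$. By (3.4) and (3.3),

$$
\|W\|\le4(1+\delta)^2\sup_y\sum_ju_{j,+}(y)u_{j,-}(y)\le0.72.\tag{3.9}
$$

*Step* 3 (Commuting the weights). In the definition of $S$ substitute

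$$
u_\alpha X_\beta=X_\beta u_\alpha+[u_\alpha,X_\beta],\qquad X_\alpha u_\beta=u_\beta X_\alpha+[X_\alpha,u_\beta].
$$

The weights commute with one another, so that

$$
\sum_\alpha u_\alpha[X_\alpha,u_\beta]=[A^*,u_\beta],\qquad\sum_\beta[u_\alpha,X_\beta]u_\beta=[u_\alpha,A].
$$

Summing the four resulting products over $\alpha$ and $\beta$, we obtain

$$
S=AA^*+E+E^*+F,\tag{3.10}
$$

where

$$
E=\sum_\beta X_\beta[A^*,u_\beta],\qquad F=\sum_{\alpha,\beta}[u_\alpha,X_\beta][X_\alpha,u_\beta].
$$

The operator $A^*$ is local, so (3.5) gives

$$
E=\sum_\beta u_\beta\,(v_\beta X_\beta u_\beta)\,[v_\beta,A^*]\,u_\beta.
$$

Here $v_\beta X_\beta u_\beta$ has one nonzero entry in each row and each column, of absolute value at most $1+\delta$ by (3.4). By Lemma 1 and (3.6),

$$
\|E\|\le(1+\delta)\delta a=0.24\,a.\tag{3.11}
$$

The operator $F$ is self-adjoint, because taking adjoints interchanges the terms $(\alpha,\beta)$ and $(\beta,\alpha)$. The term $(\alpha,\beta)$ has at most one nonzero entry in row $y$. Its absolute value is

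$$
|u_\alpha(y)-u_\alpha(y')|\,|u_\beta(y')-u_\beta(y'')|,
$$

where $y'$ is a neighbor of $y$ and $y''$ is a neighbor of $y'$. By (3.4), this is at most $\delta^2(1+\delta)^4u_\alpha(y)^2u_\beta(y)^2$. Summing over $\alpha$ and $\beta$ bounds the row sums, and we get

$$
\|F\|\le\delta^2(1+\delta)^4\le0.09.\tag{3.12}
$$

*Step* 4 (Solving for the norm). Together, (3.8)–(3.12) yield

$$
\|A^*A+AA^*-2I\|\le0.81+0.48\,a.
$$

Since $0\le A^*A\le A^*A+AA^*$, it follows that $a^2\le2.81+0.48\,a$, and so $a\le2$. Substituting this back gives $A^*A+AA^*\ge0.23\,I$. Finally, by (3.7),

$$
(A+A^*)^2=2(A^*A+AA^*)+(A-A^*)^2\ge(0.46-0.04)I.
$$

Thus the self-adjoint operator $A+A^*$ is invertible. □

PROOF OF THEOREM 4. Suppose that $D$ is invertible, and let $D_0=(D+RDR)/2$. This operator is self-adjoint and local, commutes with $R$, and differs from $D$ by an operator of finite rank.

We use two standard facts ([11], Chapter IV, Section 5): a perturbation of finite rank preserves the index of a Fredholm operator, and it preserves the essential spectrum of a self-adjoint operator. By the second fact, the kernel of $D_0$ is finite dimensional and the rest of its spectrum is bounded away from zero. Let $P$ be the orthogonal projection onto this kernel, and let $\Gamma(y)=(-1)^{y_1+\dots+y_n}$. We compute the trace of $\Gamma RP$ in two ways.

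*Step* 1 (The trace is even). A local operator interchanges the subspaces of functions supported on $\{\Gamma=1\}$ and on $\{\Gamma=-1\}$. Let $T$ and $T_0$ be the restrictions of $D$ and $D_0$ that map the first subspace to the second. Since $T$ is invertible, $T_0$ has index zero. Therefore

$$
\ker D_0=\ker T_0\oplus\ker T_0^*
$$

has even dimension. The operator $\Gamma R$ is an involution that preserves this kernel, so its eigenvalues there are $\pm1$. Hence $\operatorname{tr}(\Gamma RP)$ is an even integer.

*Step* 2 (Traces of polynomials). For a polynomial $B$ in $D_0$, define

$$
\tau(B)=\sum_y\Gamma(y)B(-y,y).
$$

By locality, only finitely many terms are nonzero. The reflection fixes only the origin, so $\tau(I)=1$.

Let $l\ge1$ and $C=D_0^{2l-1}$. Whenever $D_0(z,y)\ne0$ we have $\Gamma(y)=-\Gamma(z)$, and we always have $D_0(z,y)=D_0(-z,-y)$. Therefore

$$
\begin{aligned}
\tau(D_0^{2l})&=\sum_{y,z}\Gamma(y)\,C(-y,z)\,D_0(z,y)\\
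&=-\sum_{y,z}\Gamma(z)\,D_0(-z,-y)\,C(-y,z)=-\tau(D_0^{2l}).
\end{aligned}
$$

These sums are finite, since a nonzero term requires $\|y-z\|_1=1$ and $\|y+z\|_1\le2l-1$. Thus $\tau(D_0^{2l})=0$.

*Step* 3 (The trace equals one). Let $M=\|D_0\|+1$ and $B_k=(I-D_0^2/M^2)^k$. By Step 2, $\tau(B_k)=1$, and only points with $\|y\|_1\le k$ contribute to this sum. By the spectral theorem, $\|B_k-P\|\le\rho^k$ for some $\rho<1$. Consequently,

$$
\Big|1-\sum_{\|y\|_1\le k}\Gamma(y)P(-y,y)\Big|\le(2k+1)^n\rho^k.
$$

As $k\to\infty$, the right-hand side tends to zero. The sum on the left tends to $\operatorname{tr}(\Gamma RP)$, because $P$ has finite rank. Hence this trace equals 1, which contradicts Step 1. □

PROOF OF THEOREM 2. Dividing $H_j$ and $r_j$ by $L_j$, we may assume that $L_j=1$. Suppose that for every $y$ there is a $j$ with $|H_j(y)|>r_j$.

*Step* 1 (The convex combination attached to a point). For $\alpha=(j,\sigma)$ let

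$$
h_\alpha=\frac{\sigma H_j-r_j}{10}.
$$

Define $\theta(y)$ as the unique number greater than $\max_\alpha h_\alpha(y)$ for which

$$
\sum_\alpha\frac1{(\theta(y)-h_\alpha(y))^2}=1,
$$

and put $u_\alpha=1/(\theta-h_\alpha)$. As a function of the vector $(h_\alpha)$, the number $\theta$ is nondecreasing in each coordinate and increases by $c$ when $c$ is added to all coordinates. Since each $h_\alpha$ is $\frac1{10}$-Lipschitz, so is $\theta$. Hence each $1/u_\alpha$ is $\frac15$-Lipschitz.

*Step* 2 (The margin). By our assumption, $\max_\alpha h_\alpha>0$ at every point, and so $\theta>0$. It follows that

$$
\min(u_{j,+},u_{j,-})=\frac1{\theta+(r_j+|H_j|)/10}\le\frac{10}{r_j}.
$$

The Cauchy–Schwarz inequality and (2.3) now give

$$
\sum_ju_{j,+}u_{j,-}\le\Big(\sum_\alpha u_\alpha^2\Big)^{1/2}\Big(\sum_j\frac{100}{r_j^2}\Big)^{1/2}\le\frac18.
$$

By Theorem 3, the self-adjoint local operator $D=A+A^*$ is invertible.

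*Step* 3 (Symmetry). For all but finitely many $y$ we have $h_{j,\sigma}(-y)=h_{j,-\sigma}(y)$ for all $j,\sigma$. For such $y$, $\theta(-y)=\theta(y)$ and $u_{j,\sigma}(-y)=u_{j,-\sigma}(y)$. By (3.2), the operator

$$
RAR-A=\sum_{j,\sigma}X_{j,-\sigma}\big(Ru_{j,\sigma}R-u_{j,-\sigma}\big)
$$

has finite rank. Then so does $RDR-D$, which contradicts Theorem 4. □

PROOF OF THEOREM 1. Define a map $x:\mathbb Z^n\to Q_N$ as follows. For $1\le k\le N$, let $x_k(y)=\operatorname{sign}(y_j)$, where $j$ is the smallest index with $|y_j|\ge k$. If there is no such index, let $x_k(y)=1$.

When $y_j$ changes by 1, the set $\{k\ge1:k\le|y_j|\}$ gains or loses one element. The sign of $y_j$ is unchanged unless one of the two sets is empty. Hence at most one coordinate of $x(y)$ changes. Moreover, $x(-y)=-x(y)$ whenever $\|y\|_\infty\ge N$.

Thus the functions $H_j(y)=f_j(x(y))$ satisfy the assumptions of Theorem 2, and the result follows. □

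For a nonempty set $C\subset Q_N$, let

$$
f_C(x)=d(x,-C)-d(x,C).\tag{3.13}
$$

This function is odd and 2-Lipschitz.

PROOF OF COROLLARY 1. Identify $x\in Q_N$ with the set $S=\{k:x_k=1\}$. For (a), apply Theorem 1 to the odd 2-Lipschitz functions $V_j(S)-V_j(S^c)$.

For (b), let $C_j=\{x:V_j(S)\ge V_j(S^c)\}$. Since $C_j\cup(-C_j)=Q_N$, one of the two distances in (3.13) vanishes at each point. Hence

$$
|f_{C_j}(x)|=\max\{d(x,C_j),\,d(x,-C_j)\}.
$$

It remains to apply Theorem 1 to $f_{C_1},\dots,f_{C_n}$. □

PROOF OF COROLLARY 2. We may assume that $\lambda>0$. Let $U_i$ be the payoff function of player $i$. Write the points of $\mathbb Z^{nm}$ as $y=(y_{i,b})$, where $i$ is a player and $b$ is an action. Let $a_i(y)$ be the first action $b$ that maximizes $y_{i,b}$, and let $a_{-i}(y)$ be the resulting profile of the opponents of $i$. A step in the lattice changes the action of at most one player, so the functions

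$$
g_{i,b}(y)=\lambda^{-1}U_i(b,a_{-i}(y))
$$

are 1-Lipschitz. Let $B$ be an upper bound on their absolute values, and put

$$
r=160\sqrt{mn},\qquad t(y)=\max\{2B+r-\|y\|_\infty,\,0\}.
$$

Let $\tilde g_{i,b}(y)$ be $g_{i,b}(y)$ truncated to the interval $[-t(y),t(y)]$. These functions are again 1-Lipschitz, and they vanish outside a finite set.

Theorem 2 applies to the $nm$ functions $\tilde g_{i,b}(y)-y_{i,b}$, which are 2-Lipschitz. It gives a point $y$ with $|\tilde g_{i,b}(y)-y_{i,b}|\le r$ for all $i,b$. At this point $\|y\|_\infty\le B+r$, so $t(y)\ge B$ and the truncation has no effect. Therefore, for all $i$ and $b$,

$$
g_{i,b}(y)\le y_{i,b}+r\le y_{i,a_i(y)}+r\le g_{i,a_i(y)}(y)+2r.
$$

In the profile $a(y)$ no player can gain more than $2r\lambda\le\varepsilon$. □

PROOF OF COROLLARY 3. Let $C_1,\dots,C_n$ be the nonempty color classes of a proper coloring of $G(N,s)$. If $x\in C_j$, then $f_{C_j}(x)=d(x,-C_j)>s$. Theorem 1 implies that $s<160\sqrt n$.

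The map $x\mapsto(x,-x)$ sends $Q_N$ to sign vectors of $N$-element subsets of a $2N$-element set. The subsets corresponding to $x$ and $x'$ share exactly $d(x,-x')$ elements. Hence $K(2N,N,s)$ contains a copy of $G(N,s)$, which completes the proof of the lower bounds.

The upper bound is the Hadamard construction of [7]. Suppose that $N\ge2s^2$, and choose a power of two $h$ with $s^2<h\le2s^2$. Let $b_1,\dots,b_h$ be the rows of a Hadamard matrix, extended by zeros to length $N$. Every $x\in Q_N$ has $|\langle b_i,x\rangle|\ge\sqrt h>s$ for some $i$. Color $x$ by such an $i$ together with the sign of $\langle b_i,x\rangle$. Two points of the same color satisfy

$$
2d(x,-x')\ge|\langle b_i,x+x'\rangle|>2s,
$$

so $\chi(G(N,s))\le4s^2$. Since $K(2N,N,s)$ is a subgraph of $G(2N,2s)$, the bound $16s^2$ follows for $N\ge4s^2$. □

**4. Concluding remarks.** We have shown that the order $\sqrt n$ in Spencer's theorem depends only on oddness and the Lipschitz condition. The logarithm in (2.1) is the price of a union bound. It disappears when each point is charged through its own convex combination of the constraints, as in (3.6).

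Several questions are not settled here. Our results concern division into two parts, whereas the bound with the logarithm is proved in [9] for any prime power number of parts. When $n$ is much larger than $N$, linear functions admit the bound $O(\sqrt{N\log(2n/N)})$, and we do not know whether it extends to odd Lipschitz functions. Corollary 2 is optimal in the number of players, but we make no such claim about its dependence on the number of actions. Finally, the proof establishes existence only and does not give an efficient way of finding the vertex.
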